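\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.5cm]{geometry}
\newcommand{\tr}{\mathop{\rm tr}}
\newcommand{\Res}{\mathop{\rm Res}}
\newcommand{\ad}{\mathop{\rm ad}\nolimits}
\newcommand{\T}{{\cal T}}
\newcommand{\Q}{{\cal Q}}
\newcommand{\nn}{{\sf n}}
\newcommand{\NN}{{\sf N}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\numberwithin{equation}{section}

\begin{document}

\begin{center}
{\LARGE\bf Convergent master equation for dynamical\\[4pt]
correlation functions of the infinite $XXZ$ chain}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
The master equation of Kitanine, Maillet, Slavnov and Terras represents the generating function of the $\sigma^z$ correlations of a finite $XXZ$ chain by one multiple integral. In the infinite chain at non-zero time it becomes a series, which has so far been used formally. We prove that this series converges and equals the generating function, for every distance, every complex time and every non-zero twist. The theorem covers ground states in the massive and massless regimes, and infinite temperature at any magnetization. The $n$-th term is at most $(c\ell/n)^{n^2/4}$ for $n\ge c\ell$, where $\ell$ is linear in distance and time. As a consequence, the $k$-fold commutator of the Hamiltonian with any local operator has norm at most $c^{k+1}\sqrt{k!}$, and this growth is attained for every anisotropy. Local spectral functions of the $XXZ$ chain therefore obey a Gaussian high-frequency bound at all temperatures.
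\end{abstract}

\section{Introduction}

An exact formula for a correlation function of an integrable model is usually obtained in two steps:

{\it (i)} the function is computed on a finite lattice by algebraic means;

{\it (ii)} the thermodynamic limit is taken in the result.

\noindent For equal-time functions of spin chains the second step involves finitely many integrals. For time-dependent functions it produces an infinite series. One must then show that the series converges and that its sum is the correlation function. We do this here for the $XXZ$ chain
\begin{equation}\label{H}
H=\sum_j h_{j,j+1},\qquad
h_{j,j+1}=\sigma^x_j\sigma^x_{j+1}+\sigma^y_j\sigma^y_{j+1}+\Delta(\sigma^z_j\sigma^z_{j+1}-1).
\end{equation}
A longitudinal field commutes with $H$ and enters only through the choice of the state.

Our starting point is the master equation of \cite{KMST05a}. It holds for a finite chain with generic inhomogeneities, at equal times, and for small values of a twist parameter $\kappa$. The same paper announced a series for the time-dependent function of the infinite chain. This series was derived in \cite{KMST05b}, and Sakai \cite{Sak07} obtained its thermal analogue using \cite{GKS04}. The master equation was later extended to other models with the six-vertex $R$-matrix \cite{KKMST07} and applied to long-distance asymptotics \cite{KKMST09}. Form factor series for the same function are given in \cite{Koz18b,BGKS21}.

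These dynamical series are obtained by taking limits term by term. To our knowledge, none has been proved to converge for $\Delta\ne0$; for the series of \cite{BGKS21} the question is raised there as an open problem. A convergence theorem is known for the form factor series of the sinh-Gordon model \cite{Koz23}. Recent work on the $XXZ$ chain treats static correlations \cite{Fuk26}, transport exponents \cite{Tak26}, and counting statistics in the strong-anisotropy limit \cite{IKFS26}.

Our main result is Theorem \ref{main}. It establishes the infinite-chain, time-dependent master equation as an identity between entire functions of time, with an explicit bound on each term. The form of the integrand is due to \cite{KMST05a,KMST05b}. The convergence, its rate, and the proof that the sum is the physical correlation function are new. The proof needs no hypothesis on twisted Bethe roots or on the spectrum of a quantum transfer matrix.

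The rate of convergence settles a second question. For a general finite-range spin chain and a local operator $O$ one has
\[
\|\ad_H^kO\|\le(ck/\log k)^k,\qquad k\ge2,\qquad \ad_HO=[H,O],
\]
see \cite{Ara69,PCASA19,AD20}. There are non-integrable chains which saturate this bound \cite{Bou15,Cao21}. Numerical work indicates slower growth in interacting integrable chains, with Lanczos coefficients $b_k\sim\sqrt k$ \cite{PCASA19} and Gaussian spectral tails \cite{LMVR19}. We know of no earlier proof of such a bound for the interacting $XXZ$ chain. Theorem \ref{growth} gives $\|\ad_H^kO\|\le c^{k+1}\sqrt{k!}$ for all $\Delta$ and all local $O$, with a matching lower bound for $O=\sigma^x$.

Section 2 collects the tools of the algebraic Bethe ansatz, and Section 3 defines the generating function and the states. Section 4 contains the main theorem and the part of its proof common to all states. The proof is completed for ground states in Section 5 and for infinite temperature in Section 6. Section 7 treats the growth of local operators. Two computations are placed in the appendices. The letter $c$ denotes positive constants which may change from line to line.

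\section{Algebraic Bethe ansatz and twisted transfer matrix}

Put $s(x)=\sinh x$ and $\Delta=\cosh\eta$, with $s(\eta)\ne0$. The point $\Delta=1$ is included by taking $s(x)=x$ and $\eta=i$. We write
\[
\varphi(x)=\frac{s(\eta)}{s(x)s(x+\eta)},\qquad
K(x)=\varphi(x)+\varphi(-x)=\frac{s(2\eta)}{s(x+\eta)s(x-\eta)},\qquad
\nn_j=\frac{1-\sigma_j^z}2 .
\]

Consider a ring of $M$ sites, with site $M$ also called $0$. The inhomogeneities $\xi_1,\dots,\xi_M$ will always be close to $\eta/2$. Let $R(\lambda)$ be the six-vertex $R$-matrix with weights $s(\lambda+\eta)$, $s(\lambda)$, $s(\eta)$. Let $A,B,C,D$ be the entries of the monodromy matrix $R_{aM}(\lambda-\xi_M)\cdots R_{a1}(\lambda-\xi_1)$, as in \cite{KMST05a}. Define
\[
\T_\kappa=A+\kappa\theta D,\qquad \T=\T_1,\qquad
a(\lambda)=\prod_{j}s(\lambda-\xi_j+\eta),\qquad d(\lambda)=\theta\prod_js(\lambda-\xi_j).
\]
The background twist $\theta$ equals $1$ except in Section \ref{inf}.

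At fixed $\kappa$ the operators $\T_\kappa(\lambda)$ commute. Exchanging two neighbouring inhomogeneities conjugates the monodromy matrix by an invertible operator which conserves the number of down spins. We use the following standard identities \cite{KMT99,MT00,KMST05b}:
\begin{align}
&\prod_{j=1}^l\T_\kappa(\xi_j)=(\kappa\theta)^{\nn_1+\dots+\nn_l}\prod_{j=1}^l(A+D)(\xi_j),
\qquad \prod_{j=1}^M(A+D)(\xi_j)\ \hbox{ is a scalar},\label{isp}\\
&\T_\kappa(\xi_j)\,\T_\kappa(\xi_j-\eta)=\kappa\,a(\xi_j)\,d(\xi_j-\eta).\label{inv}
\end{align}
For the homogeneous ring, $\xi_j=\eta/2$ and $\theta=1$, one has
\begin{equation}\label{trace}
2s(\eta)\,\partial_\lambda\log\T_\kappa(\lambda)\big|_{\lambda=\eta/2}=H_\kappa+{\rm const}.
\end{equation}
Here $H_\kappa$ is $H$ with $h_{0,1}$ replaced by $\kappa^{\nn_1}h_{0,1}\kappa^{-\nn_1}$, and the constant does not depend on $\kappa$.

For a finite set $\{\mu\}$ let
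\[
P_\pm(u|\{\mu\})=\prod_as(\mu_a-u\pm\eta),\qquad
\tau_\kappa(u|\{\mu\})=\frac{a(u)P_+(u|\{\mu\})+\kappa\, d(u)P_-(u|\{\mu\})}{\prod_as(\mu_a-u)} .
\]
A set $\Lambda=\{\Lambda_1,\dots,\Lambda_N\}$ solves the Bethe equations if $\mathfrak a(\Lambda_j)=-1$ for all $j$, where
\[
\mathfrak a(u)=\frac{d(u)P_-(u|\Lambda)}{a(u)P_+(u|\Lambda)}.
\]
The vectors $\prod_jB(\Lambda_j)|0\rangle$ and $\langle0|\prod_jC(\Lambda_j)$ are then eigenvectors of $\T(u)$ with eigenvalue $\tau_1(u|\Lambda)$. Their pairing is proportional to the determinant of the Gaudin matrix \cite{Kor82}
\begin{equation}\label{gaudin}
G_{jk}=\delta_{jk}\,\nu_j^{-1}+K(\Lambda_j-\Lambda_k),\qquad \nu_j^{-1}=(\log\mathfrak a)'(\Lambda_j).
\end{equation}

We call the Bethe state {\sl regular} if its roots are distinct and none of $a(\Lambda_j)$, $d(\Lambda_j)$, $s(\Lambda_j-\Lambda_k+\eta)$, $\nu_j^{-1}$, $\det G$ vanishes. The pairing is then non-zero, and $\langle\cdot\rangle_\Lambda$ denotes the normalized expectation value. To a regular state we attach the measure $\nu=\sum_j\nu_j\delta_{\Lambda_j}$ and the solution $\rho$ of
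\begin{equation}\label{lie}
\rho(\lambda,w)+\int K(\lambda-\mu)\,\rho(\mu,w)\,\nu(d\mu)=\varphi(\lambda-w).
\end{equation}
Equivalently, $\nu_j\rho(\Lambda_j,w)=\sum_k(G^{-1})_{jk}\varphi(\Lambda_k-w)$.

\section{Generating function and states}\label{states}

Let $\NN_{>m}=\sum_{j>m}\nn_j$ and $O(t)=e^{itH}Oe^{-itH}$. On a long open chain define, for $m\in\mathbb Z$ and $\kappa\ne0$,
\begin{equation}\label{X}
X_\kappa(m,t)=\kappa^{\NN_{>0}}\,\kappa^{-\NN_{>m}(t)}
=e^{itH_\kappa}\,\kappa^{\NN_{>0}-\NN_{>m}}\,e^{-itH}.
\end{equation}
Its Taylor coefficients in $t$ obey
\begin{equation}\label{rec}
(k+1)X_{k+1}=i[H,X_k]+i(H_\kappa-H)X_k .
\end{equation}
Each $X_k$ is therefore a local operator, the same on every sufficiently long chain or ring.

By Araki's theorem \cite{Ara69}, $O(t)$ converges in norm in the infinite-volume limit, locally uniformly in $t\in\mathbb C$, for every local $O$. The same holds for \eqref{X}, because $Y=e^{itH_\kappa}e^{-itH}$ solves the linear equation $Y'=iY\cdot(H_\kappa-H)(t)$. For a state $\omega$ of the infinite chain, the generating function
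\[
\Q_\kappa(m,t)=\omega\bigl(X_\kappa(m,t)\bigr)
\]
is thus entire in $t$. If $\omega$ is translation invariant, then, as in \cite{KMST05b},
\[
\omega\bigl(\nn_1\,\nn_{m+1}(t)\bigr)=\tfrac12\,\partial_\kappa^2\bigl[\Q_\kappa(m+1,t)-2\Q_\kappa(m,t)+\Q_\kappa(m-1,t)\bigr]_{\kappa=1}.
\]

We consider three families of states. Each comes with a contour ${\cal C}$, a number $p$, the measure
\[
\nu(d\lambda)=p\,\frac{d\lambda}{2\pi i}\quad\hbox{on }{\cal C},
\]
and the solution $\rho(\lambda,w)$ of \eqref{lie} for $w$ near $\eta/2$.

\medskip\noindent{\bf (a) Ground states.}
Let $\Delta>-1$ and $0<{\cal D}<1/2$. For $\Delta>1$ we also allow ${\cal D}=1/2$. Let $\omega$ be any weak-$*$ limit point of the ground states of even rings in the sectors with $N\le M/2$ down spins, where $N/M\to{\cal D}$. Here $p=1$.

For $|\Delta|<1$ take $\eta=i\zeta$ with $0<\zeta<\pi$, and for $\Delta=1$ put $\zeta=1$. In both cases ${\cal C}=[-q,q]$. For $\Delta>1$ take $\eta>0$ and let ${\cal C}$ run from $iq$ to $-iq$. The endpoint $q$ is fixed by $\int\rho(\lambda,\eta/2)\,\nu(d\lambda)={\cal D}$.

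We use the following results of Yang and Yang \cite{YY66} and Kozlowski \cite{Koz18a}.
\begin{itemize}
\item Equation \eqref{lie} is uniquely solvable, and $\rho(\lambda,\eta/2)\,\nu(d\lambda)$ has a strictly positive density on ${\cal C}$.
\item The ground state of each sector is unique. It is a Bethe state with distinct roots on the line carrying ${\cal C}$.
\item The maximal distance of the roots from ${\cal C}$ tends to zero, and
\begin{equation}\label{cond}
\frac1M\sum_j\delta_{\Lambda_j}\longrightarrow\rho(\lambda,\eta/2)\,\nu(d\lambda)\qquad\hbox{weakly}.
\end{equation}
\end{itemize}

\noindent{\bf (b) Massless antiferromagnet in zero field.}
Let $0<\Delta\le1$, and let $\omega$ be any weak-$*$ limit point of the states (a) as ${\cal D}\to1/2$. In other words, the field is removed after the thermodynamic limit. Here $p=1$, ${\cal C}=\mathbb R$, and
\begin{equation}\label{rhoinf}
\rho(\lambda,w)=\frac{\pi/\zeta}{\sinh\frac\pi\zeta(\lambda-w)} .
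\end{equation}

\noindent{\bf (c) Infinite temperature.}
Let $\Delta\ne-1$ be real and $0\le p\le1$. Let $\omega$ be the product state with density matrix ${\rm diag}(1-p,p)$ on each site. The contour ${\cal C}$ is a positively oriented circle around $\eta/2$, so small that $s(\lambda-\mu+\eta)\ne0$ for all $\lambda,\mu$ on or inside it. For $w$ inside ${\cal C}$, one residue shows that \eqref{lie} is solved by
\begin{equation}\label{rhop}
\rho(\lambda,w)=\varphi(\lambda-w)-p\,K(\lambda-w).
\end{equation}
The value $\Delta=-1$ reduces to $\Delta=1$, since conjugation by $\prod_j\sigma^z_{2j}$ maps $H(\Delta)$ to $-H(-\Delta)$.

\section{Master equation for the infinite chain}

Let $\Gamma=\Gamma_+\cup\Gamma_-$ consist of the positively oriented circles
\[
\Gamma_+:\ |z-\eta/2|=r,\qquad \Gamma_-:\ |z+\eta/2|=2r,
\]
with $r$ small. A variable $z_k$ has sign $+$ or $-$ according as it lies near $\eta/2$ or near $-\eta/2$. We set $w_k=z_k$ for sign $+$ and $w_k=z_k+\eta$ for sign $-$, so that all $w_k$ are near $\eta/2$. Define
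\begin{align}
V_\pm(u)&=\prod_{a=1}^n\frac{s(z_a-u\pm\eta)}{s(\lambda_a-u\pm\eta)},\nonumber\\
{\cal M}_{jk}&=V_+(\lambda_j)\,\varphi(z_k-\lambda_j)+\kappa\,V_-(\lambda_j)\,\varphi(\lambda_j-z_k),\nonumber\\
\Phi_n(\lambda|z)&=\det_n{\cal M}\cdot\prod_{k:\,+}\frac1{V_+(z_k)}\prod_{k:\,-}\frac{-1}{\kappa V_-(z_k)}.\label{Phi}
\end{align}
Distance and time enter through
\[
g_{m,t}(\lambda)=\left(\frac{s(\lambda+\eta/2)}{s(\lambda-\eta/2)}\right)^{m}e^{itE(\lambda)},\qquad
E(\lambda)=2s(\eta)\,\varphi(\lambda-\eta/2).
\]

\begin{thm}\label{main}
Let $\omega$ be one of the states {\rm(a), (b), (c)}. For all $m\in\mathbb Z$, $t\in\mathbb C$ and $\kappa\in\mathbb C\setminus\{0\}$,
\begin{equation}\label{master}
\Q_\kappa(m,t)=\sum_{n=0}^\infty I_n,
\end{equation}
where $I_0=1$ and
\[
I_n=\frac{p^n}{(n!)^2}\int\limits_{{\cal C}^n}\frac{d^n\lambda}{(2\pi i)^n}\oint\limits_{\Gamma^n}\frac{d^nz}{(2\pi i)^n}
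\prod_{j=1}^n\frac{g_{m,t}(z_j)}{g_{m,t}(\lambda_j)}\;\Phi_n(\lambda|z)\,\det_n\bigl[\rho(\lambda_j,w_k)\bigr].
\]
Put $\ell=1+|m|+|t|+\bigl|\log|\kappa|\bigr|$. There is a constant $c$, depending only on $\Delta$ and on the state, such that
\begin{equation}\label{bounds}
|I_n|\le e^{-n^2+c\ell n}\quad(n\ge0),\qquad
|I_n|\le\Bigl(\frac{c\ell}n\Bigr)^{n^2/4}\quad(n\ge c\ell).
\end{equation}
In particular, $|\Q_\kappa(m,t)|\le e^{c\ell^2}$.
\end{thm}

{\sl Remark 1.} For ground states, \eqref{master} is the series announced in eq.~(7.2) of \cite{KMST05a}. At $t=0$ and $m\ge0$ it terminates at $n=m$ and becomes the equal-time representation of \cite{KMST02}. Any non-zero $\kappa$ may be inserted directly in the integrand.

{\sl Remark 2.} The two radii must differ, because the integrand has a pole at $w_a=w_b$ for variables of opposite signs. The value of $I_n$ does not depend on $r$.

\medskip
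The plan of the proof is to show that the series is entire in $t$ and has the same Taylor coefficients as $\Q_\kappa$. Each coefficient is computed from a finite product of transfer matrices.

We need the terms of the series for a general measure $\nu$ and a general function $g$:
\begin{align*}
J_n(z)&=\frac1{n!}\int\prod_{j=1}^n\frac{\nu(d\lambda_j)}{g(\lambda_j)}\;\Phi_n(\lambda|z)\det_n\bigl[\rho(\lambda_j,w_k)\bigr],\\
I_n[g]&=\frac1{n!}\oint\limits_{\Gamma^n}\prod_{k=1}^n\frac{g(z_k)\,dz_k}{2\pi i}\;J_n(z).
\end{align*}
For points $x_1,\dots,x_L$ and $y_1,\dots,y_{L'}$ near $\eta/2$ put
\begin{align}
X[x,y]&=\prod_a\T_\kappa(x_a)\prod_b\T_\kappa(y_b)^{-1}\cdot\prod_b\T(y_b)\prod_a\T(x_a)^{-1},\label{rows}\\
g_{x,y}(z)&=\prod_a\frac{s(z-x_a+\eta)}{s(z-x_a)}\prod_b\frac{s(z-y_b)}{s(z-y_b+\eta)}.\nonumber
\end{align}
The poles of $g_{x,y}$ form the set $Z=\{x_a\}\cup\{y_b-\eta\}$.

\begin{lemma}\label{finite}
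Let $x_a,y_b$ be pairwise distinct inhomogeneities of the ring, and let $\Lambda$ be a regular Bethe state with data $\nu,\rho$. Then, with $g=g_{x,y}$,
\begin{equation}\label{ressum}
\langle X[x,y]\rangle_\Lambda=\sum_{n=0}^{L+L'}\ \sum_{\{z\}\subset Z,\ |\{z\}|=n}J_n(z)\prod_{k=1}^n\Res_{z_k}g .
\end{equation}
\end{lemma}

This is a specialization of the finite-chain formula of \cite{KMST05a}; see Appendix \ref{appA}.

Let ${\cal B}$ be the closed disc $|w-\eta/2|\le r_0$, where $r_0\le1$ is so small that $s(w-w'+\eta)$ and $s(w-w')/(w-w')$ do not vanish on ${\cal B}^2$. We call $(\nu,\rho)$ {\sl admissible} if:
\begin{itemize}
\item $\nu$ is a finite complex measure with compact support;
\item the support avoids ${\cal B}$ and ${\cal B}-\eta$, modulo the periods of $s$;
\item $s(\lambda-\mu+\eta)\ne0$ for $\lambda,\mu$ in the support;
\item $\rho$ is continuous on ${\rm supp}\,\nu\times{\cal B}$ and holomorphic in $w$.
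\end{itemize}
The data (a) and (c) are admissible for small $r_0$. We take $r\le r_0/2$.

\begin{lemma}\label{conv}
Let $(\nu,\rho)$ be admissible.

1) The terms $I_n[g_{m,t}]$ satisfy \eqref{bounds}. The constant depends only on $\eta$, on $r_0$, on a compact set which contains ${\rm supp}\,\nu$ and satisfies the conditions above, and on bounds for $|\rho|$ and the total variation of $\nu$.

2) Let $x_a,y_b$ be pairwise distinct and inside $\Gamma_+$. Then $I_n[g_{x,y}]$ equals the $n$-th term on the right of \eqref{ressum}. It vanishes for $n>L+L'$.
\end{lemma}

{\sl Proof.} Fix the signs, with $n_+$ variables of sign $+$ and $n_-$ of sign $-$.

In ${\cal M}_{jk}$ the poles of $\varphi$ at $z_k-\lambda_j=\mp\eta$ cancel against zeros of $V_\pm(\lambda_j)$. The remaining poles, at $z_k=\lambda_j$, are excluded by admissibility. Thus $\det{\cal M}$ is holomorphic for $w\in{\cal B}^n$.

The only vanishing denominators in \eqref{Phi} come from pairs $(a,b)$ of signs $(+,-)$. Such a pair gives one factor $s(w_b-w_a)$ in $V_+(z_a)$ and one factor $s(w_a-w_b)$ in $V_-(z_b)$. Hence
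\begin{equation}\label{N}
\Phi_n\,\det_n\bigl[\rho(\lambda_j,w_k)\bigr]=\frac{{\cal N}(\lambda|w)}{\prod_{a:\,+}\prod_{b:\,-}s(w_a-w_b)^2},
\end{equation}
where ${\cal N}$ is holomorphic on ${\cal B}^n$. Bounding each factor separately, and each determinant by the sum of its $n!$ terms, gives
\begin{equation}\label{crude}
\int\prod_j|\nu|(d\lambda_j)\ \sup_{w\in{\cal B}^n}|{\cal N}|\le c^{n^2}e^{n|\log|\kappa||}.
\end{equation}

The determinant of $\rho$ is antisymmetric in all the $w_k$. The determinant of ${\cal M}$ is antisymmetric within each group of equal sign. Therefore ${\cal N}$ is divisible by
\begin{equation}\label{vdm}
\prod_{a<b}(w_a-w_b)\ \cdot\prod_{a<b,\ \rm equal\ signs}(w_a-w_b),
\end{equation}
a homogeneous polynomial of degree $\delta=n_+^2+n_-^2+n_+n_--n$.

1) By the Schwarz lemma, applied on complex lines through the centre of ${\cal B}^n$, we have $|{\cal N}|\le(2r/r_0)^\delta\sup|{\cal N}|$ on the contours. The denominator of \eqref{N} is at least $(r/c)^{2n_+n_-}$ in modulus, and the lengths of the contours contribute $r^n$. The total power of $r$ is
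\[
\delta-2n_+n_-+n=n_+^2+n_-^2-n_+n_-\ \ge\ n^2/4 .
\]
Furthermore $|g_{m,t}|\le e^{c\ell/r}$ on $\Gamma$, and $|1/g_{m,t}|\le e^{c\ell}$ on the support of $\nu$. Summing over the $2^n$ choices of signs, we obtain
\[
|I_n[g_{m,t}]|\le(cr)^{n^2/4}\,e^{c\ell n/r},\qquad 0<r\le r_0/2 .
\]
A fixed small $r$ gives the first bound in \eqref{bounds}. The choice $r=\ell/n$ gives the second.

2) By \eqref{vdm}, the poles of \eqref{N} at $w_a=w_b$ are simple, and \eqref{N} vanishes when two variables of equal sign coincide. Integrate first over the variables of sign $+$. Since $\Gamma_-$ has the larger radius, the only enclosed poles are those of $g_{x,y}$, and each $x_a$ is used at most once.

Now consider a variable of sign $-$. The possible simple pole at $w_b=x_a$ is cancelled by the zero of $g_{x,y}(w_b-\eta)$ at that point. Only the poles $w_b\in\{y\}$ remain, each used at most once. Every subset of $Z$ occurs in $n!$ orders. $\Box$

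\medskip
Lemma \ref{finite} requires the spectral parameters to be inhomogeneities. The next lemma removes this restriction at any fixed order of the Taylor expansion.

\begin{lemma}\label{sym}
Let $F(u,v)$ be holomorphic near the origin of $\mathbb C^l\times\mathbb C^M$ and symmetric in $v$, with $M\ge l$. Suppose that $F(u,(u,v'))=0$ for all small $u$ and $v'\in\mathbb C^{M-l}$. Then $F(u,0)=O(|u|^{M-l+1})$.
\end{lemma}

{\sl Proof.} Let $F_k$ be the homogeneous part of degree $k\le M-l$. It is a polynomial in $u$ and in the first $k$ power sums of $v$, and it vanishes at $v=(u,v')$ for all complex $u,v'$. By Newton's identities, for any $u$ we can choose $v'$ so that these $k$ power sums of $(u,v')$ are zero. Hence $F_k(u,0)=0$. $\Box$

\begin{lemma}\label{taylor}
Fix $m$ and $k\ge1$. Put $L=k+|m|$ and $L'=L-m$, and let $M$ be sufficiently large in terms of $k$ and $m$. For $\xi$ near the homogeneous point, let $\langle\cdot\rangle_\xi$ be a linear functional on the operators of the ring, and let $(\nu_\xi,\rho_\xi)$ be admissible. Suppose that
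\[
F(x,y,\xi)=\langle X[x,y]\rangle_\xi-\sum_{n\le L+L'}I_n[g_{x,y}]
\]
is holomorphic, is symmetric in $\xi$, and vanishes for $\xi=(x,\xi',y)$. Then, at the homogeneous point,
\[
\langle X_\kappa(m,t)\rangle=\sum_{n=0}^\infty I_n[g_{m,t}]+O(t^{k+1}).
\]
\end{lemma}

{\sl Proof.} Choose complex numbers $\gamma_1,\dots,\gamma_L$ with
\[
\sum_a\gamma_a=2i\,s(\eta),\qquad\sum_a\gamma_a^j=0\quad(2\le j\le k).
\]
Set $x_a=\eta/2+t\gamma_a$ and $y_b=\eta/2$. Expand the logarithms of the commuting operators $\T_\kappa(x_a)\T_\kappa(\eta/2)^{-1}$ in $t$. By \eqref{trace} and \eqref{isp},
\[
X[x,y]=e^{itH_\kappa}\,\T_\kappa(\eta/2)^m\,\T(\eta/2)^{-m}\,e^{-itH}+O(t^{k+1})=X_\kappa(m,t)+O(t^{k+1}).
\]
The same expansion gives $g_{x,y}=g_{m,t}\,(1+O(t^{k+1}))$, uniformly on $\Gamma$ and on ${\rm supp}\,\nu$. So $I_n[g_{x,y}]=I_n[g_{m,t}]+O(t^{k+1})$ for each $n$.

For $n>L+L'$ we have $I_n[g_{x,y}]=0$, by Lemma \ref{conv} and continuity in $x,y$. The series $\sum_nI_n[g_{m,t}]$ converges locally uniformly in $t$, so its Taylor coefficients may be computed term by term. Finally, Lemma \ref{sym} gives $F=O(t^{k+1})$ at the homogeneous point once $M\ge k+L+L'$. $\Box$

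\section{Ground states}

We prove Theorem \ref{main} in case (a). Let ${\cal C}'$ be a compact neighbourhood of ${\cal C}$, within its line, on which $\rho(\lambda,\eta/2)\ne0$. It contains all the roots for large $M$. By \eqref{cond} and \eqref{lie},
\[
\frac1M(\log\mathfrak a)'(\lambda)=\varphi(\lambda-\eta/2)-\frac1M\sum_jK(\lambda-\Lambda_j)\longrightarrow\rho(\lambda,\eta/2)
\]
uniformly on ${\cal C}'$. Hence the measures $\nu_M=\sum_j\nu_j\delta_{\Lambda_j}$ have bounded total variation and converge weakly to $\nu$.

Let ${\sf K}_M$ and ${\sf K}$ be the integral operators of \eqref{lie} for $\nu_M$ and $\nu$, acting on continuous functions on ${\cal C}'$. We use the usual argument for collectively compact operators \cite{Ans71}. The ${\sf K}_M$ converge strongly to ${\sf K}$, and they map the unit ball into one bounded equicontinuous family. Therefore $\|({\sf K}-{\sf K}_M){\sf K}_M\|\to0$. The identity
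\[
\bigl(1-(1+{\sf K})^{-1}{\sf K}_M\bigr)(1+{\sf K}_M)=1+(1+{\sf K})^{-1}({\sf K}-{\sf K}_M){\sf K}_M
\]
shows that $1+{\sf K}_M$ has a uniformly bounded inverse for large $M$. Consequently $\det G\ne0$, the ground state is regular, and $\rho_M\to\rho$ uniformly on ${\cal C}'\times{\cal B}$.

Fix a large $M$. Up to non-zero diagonal factors, $G$ is the Jacobian of the Bethe equations. The roots therefore extend to holomorphic functions $\Lambda(\xi)$ near the homogeneous point. These functions are symmetric in $\xi$, because the equations are.

Take $\langle\cdot\rangle_\xi=\langle\cdot\rangle_{\Lambda(\xi)}$, with its own data $\nu,\rho$. The function $F$ of Lemma \ref{taylor} is holomorphic. It is symmetric in $\xi$, by the exchange property of the monodromy matrix. It vanishes for $\xi=(x,\xi',y)$, by Lemma \ref{finite}, Lemma \ref{conv} and continuity. Hence, for fixed $k$ and all large $M$, the ground state expectation of $X_k$ is the $k$-th Taylor coefficient of the series built from $(\nu_M,\rho_M)$.

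Let $M\to\infty$. Each term of this series converges to $I_n$, locally uniformly in $t$, and the bounds \eqref{bounds} hold uniformly in $M$. So the sums converge locally uniformly, together with their Taylor coefficients. The entire functions $\Q_\kappa(m,t)$ and $\sum_nI_n$ thus have the same Taylor series. This proves case (a).

In case (b) the contour is not compact, and \eqref{crude} needs a separate proof.

\begin{lemma}\label{zero}
For $0<\Delta\le1$, the estimate \eqref{crude} holds uniformly in $0<q\le\infty$, with an integrable majorant of $\sup_w|{\cal N}|$ independent of $q$. As $q\to\infty$, the solution of \eqref{lie} converges to \eqref{rhoinf}.
\end{lemma}

The proof is in Appendix \ref{appB}. In the proof of Lemma \ref{conv}, part 1, compactness was used only for \eqref{crude} and for the bound on $1/g_{m,t}$. The latter bound holds on all of $\mathbb R$. So \eqref{bounds} holds uniformly in $q\le\infty$.

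As ${\cal D}\to1/2$ we have $q\to\infty$ \cite{YY66}, and each $I_n$ converges by dominated convergence. Comparing Taylor coefficients as before proves case (b).

\section{Infinite temperature}\label{inf}

Let $\varrho={\rm diag}(1-p,p)^{\otimes M}$. We apply Lemma \ref{taylor} with the functional $\tr(\varrho\,\cdot\,)$ and the data (c), which do not depend on $\xi$. The function $F$ is holomorphic. It is symmetric in $\xi$, since $\varrho$ is a function of the number of down spins.

By Lemma \ref{conv}, part 2, it remains to prove one statement: for $\xi=(x,\xi',y)$ with distinct entries, $\tr(\varrho X[x,y])$ equals the right side of \eqref{ressum} with the data (c). We compute this trace in a Bethe basis at large background twist, an idea that goes back to the completeness proof of \cite{TV95}.

\medskip
{\sl The trace does not depend on $\theta$.} Let $\NN_x$ and $\NN_y$ count the down spins on the first $L$ and the last $L'$ sites. By \eqref{isp},
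\[
\prod_a\T_\kappa(x_a)=(\kappa\theta)^{\NN_x}{\sf U},\qquad
\prod_b\T_\kappa(y_b)^{-1}=(\kappa\theta)^{-\NN_y}{\sf U}',
\]
where ${\sf U}$ and ${\sf U}'$ are independent of $\kappa$ and $\theta$. Hence
\[
X[x,y]=\theta^{\NN_x}\,\kappa^{\NN_x}\,{\sf U}\,\kappa^{-\NN_y}\,{\sf U}^{-1}\,\theta^{-\NN_x}.
\]
Since $\varrho$ commutes with $\NN_x$, the factors containing $\theta$ drop out of the trace.

\medskip
{\sl Bethe states for $\theta\to\infty$.} For each $S\subset\{1,\dots,M\}$, the implicit function theorem gives a solution
\[
\Lambda_j=\xi_j+\epsilon_j\quad(j\in S),\qquad 0\ne\epsilon_j=O(1/\theta).
\]
Here $\nu_j=\epsilon_j(1+O(1/\theta))$, so the state is regular. Its eigenvalue satisfies
\[
\theta^{-1}\tau_1(u|\Lambda)\longrightarrow\prod_{j\notin S}s(u-\xi_j)\prod_{j\in S}s(u-\xi_j+\eta).
\]
These $2^M$ functions are distinct. For large $\theta$ the Bethe vectors and their duals therefore form biorthogonal bases, and
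\begin{equation}\label{bern}
\tr(\varrho X[x,y])=\sum_Sp^{|S|}(1-p)^{M-|S|}\langle X[x,y]\rangle_S .
\end{equation}
Put $\chi(\xi_j)=1$ for $j\in S$ and $\chi(\xi_j)=0$ otherwise. Then \eqref{bern} is an average over independent Bernoulli variables $\chi(\xi_j)$ of mean $p$.

Let $w$ be one of the inhomogeneities. Then $\nu_j\varphi(\Lambda_j-w)$ tends to $1$ if $w=\xi_j$, and to $0$ otherwise. By \eqref{gaudin}, $\nu_j\rho_S(\Lambda_j,w)$ has the same limit. Equation \eqref{lie} now gives
\[
\rho_S(\lambda,w)=\varphi(\lambda-w)-\chi(w)K(\lambda-w)+O(1/\theta),
\]
with an error which is holomorphic in $\lambda$ and uniform inside ${\cal C}$.

\medskip
{\sl The limit of one term of \eqref{ressum}.} Fix $\{z\}\subset Z$, so that $\{w\}\subset\{x\}\cup\{y\}$. Put
\[
\Psi(\lambda)=\Phi_n(\lambda|z)\Big/\prod_jg_{x,y}(\lambda_j).
\]
Inside ${\cal C}$, the simple poles of $\det{\cal M}$ at $\lambda_j=z_k\in\{x\}$ are cancelled by zeros of $1/g_{x,y}$. The pole of $1/g_{x,y}$ at $\lambda_j=y_b$ is cancelled by a zero of $1/V_-(z_k)$ if $y_b=w_k$. Thus the only singularities of $\Psi$ are simple poles at the points $y_b\notin\{w\}$.

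The determinant of $\rho_S$ has simple poles at the points of $\{w\}$. So the product has at most simple poles in each $\lambda_j$, all located at inhomogeneities. Since $\nu_j/\epsilon_j\to1$, the sums over roots turn into residues:
\begin{equation}\label{limJ}
J_n(z)\longrightarrow\sum_{\alpha\subset\{\xi\},\ |\alpha|=n}\ \prod_{\xi\in\alpha}\chi(\xi)\ \Res_{\lambda=\alpha}
\Bigl\{\Psi(\lambda)\det_n\bigl[\varphi(\lambda_j-w_k)-\chi(w_k)K(\lambda_j-w_k)\bigr]\Bigr\}.
\end{equation}

The expression \eqref{limJ} has degree at most one in each Bernoulli variable. To see this, suppose $w_k\in\alpha$. The pole at $\lambda_j=w_k$ then comes from the entry $(j,k)$ alone. Taking its residue removes column $k$, which is the only column containing $\chi(w_k)$. If $w_k\notin\alpha$, the variable $\chi(w_k)$ occurs only in column $k$.

Averaging \eqref{limJ} therefore replaces every $\chi$ by $p$. The matrix becomes \eqref{rhop}, and the prefactor becomes $p^n$. The sum of residues equals $1/n!$ times the integral over ${\cal C}^n$. Indeed, the integrand vanishes when two $\lambda_j$ coincide, so no pole is used twice. The result is $J_n(z)$ for the data (c).

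Letting $\theta\to\infty$ in \eqref{bern} gives the required statement. Lemma \ref{taylor} then identifies all Taylor coefficients of the two sides of \eqref{master}. This completes the proof of Theorem \ref{main}. $\Box$

\section{Growth of local operators}

We write $\|O\|$ for the operator norm and $\|O\|_2$ for the Hilbert--Schmidt norm defined by the normalized trace.

\begin{thm}\label{growth}
For every real $\Delta$ and every local operator $O$ there is a constant $c$ such that
\begin{equation}\label{upper}
\|\ad_H^kO\|\le c^{k+1}\sqrt{k!}\quad(k\ge0),\qquad\|O(t)\|\le c\,e^{c|t|^2}\quad(t\in\mathbb C).
\end{equation}
Moreover, for every real $\Delta$,
\begin{equation}\label{lower}
\|\ad_H^k\sigma_0^x\|\ge\|\ad_H^k\sigma_0^x\|_2\ge2^k\sqrt{k!}\,.
\end{equation}
\end{thm}

{\sl Proof.} We may assume $\Delta\ne-1$. Call an operator-valued power series $\sum_kA_kt^k$ {\sl Gaussian} if $\|A_k\|\le c^{k+1}/\sqrt{k!}$ for some $c$. By Cauchy's estimate on $|t|=\sqrt k$, this is equivalent to a bound $c\,e^{c|t|^2}$ on its sum. Sums and products of Gaussian series are Gaussian. It is therefore enough to treat $\sigma_0^-(t)$, since all local operators are generated by the translates of $\sigma_0^-$ and their adjoints.

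\medskip
{\sl Step 1.} Let $Y(t)=X_\kappa(0,t)=\sum_kY_kt^k$. For $|\kappa|=1$ the operator $H_\kappa$ is self-adjoint. Cyclicity of the trace and Theorem \ref{main}, case (c) with $p=1/2$, give
\[
\|Y(t)\|_2^2=\Q_\kappa(0,t-\bar t)\le e^{c(1+|t|)^2}.
\]
Hence $\|Y_k\|_2\le c^{k+1}/\sqrt{k!}$, uniformly on $|\kappa|=1$.

By \eqref{rec}, $Y_k$ acts on at most $2k$ sites, so $\|Y_k\|\le2^k\|Y_k\|_2$. Also, $Y_k$ is a Laurent polynomial in $\kappa$ with exponents between $-k$ and $k$. The maximum principle now gives
\[
\|Y_k\|\le c^{k+1}\max(|\kappa|,|\kappa|^{-1})^k/\sqrt{k!}\qquad\hbox{for all }\kappa\ne0 .
\]
Thus $Y(t)$ is Gaussian for every $\kappa\ne0$. By Cauchy's estimate in $\kappa$, so is
\[
\partial_\kappa Y|_{\kappa=1}=\NN_{>0}-\NN_{>0}(t).
\]
Subtracting this series from its translate shows that $\nn_0(t)$ is Gaussian.

\medskip
{\sl Step 2.} We use the quantum group symmetry of \cite{PS90}. Let ${\sf q}+{\sf q}^{-1}=2\Delta$. On an open chain, a check on two sites shows that
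\[
{\sf F}=\sum_j{\sf q}^{\,j}\,\sigma_j^-\,{\sf q}^{2\NN_{>j}}
\qquad\hbox{commutes with each}\qquad
h_{j,j+1}+\tfrac12({\sf q}-{\sf q}^{-1})(\sigma_j^z-\sigma_{j+1}^z).
\]
The added terms sum to boundary fields. On a long chain these do not affect a given Taylor coefficient of $\sigma_0^-(t)$, $\nn_0(t)$ or $Y(t)$. Evolving the identity $[\nn_0,{\sf F}]=\sigma_0^-{\sf q}^{2\NN_{>0}}$ in time, we obtain
\begin{equation}\label{qg}
\sigma_0^-(t)=\Bigl([\nn_0(t),{\sf F}]\,{\sf q}^{-2\NN_{>0}}\Bigr)\,X_{{\sf q}^2}(0,t).
\end{equation}

The $k$-th Taylor coefficient $A_k$ of $\nn_0(t)$ acts on the sites $|j|\le k$ and conserves the number of down spins. So it commutes with the terms $|j|>k$ of ${\sf F}$. In the remaining $2k+1$ terms of $[A_k,{\sf F}]{\sf q}^{-2\NN_{>0}}$, the factors ${\sf q}^{\pm2\NN_{>k}}$ cancel. What is left has norm at most $c^{k+1}\|A_k\|$. Both factors in \eqref{qg} are therefore Gaussian, which proves \eqref{upper}.

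\medskip
{\sl Step 3.} Write $H=H_++H_0+H_-$, where $H_+=2\sum_j\sigma_j^+\sigma_{j+1}^-$, $H_-=H_+^\dagger$, and $H_0$ is diagonal. Grade local operators by the eigenvalue of the commutator with $\sum_jj\,\nn_j$. Different degrees are orthogonal for the trace. The operators $H_\pm$ have degree $\pm1$, while $H_0$ and $\sigma_0^x$ have degree $0$.

The component of degree $k$ of $\ad_H^k\sigma_0^x$ is $\ad_{H_+}^k\sigma_0^x$, which does not depend on $\Delta$. We evaluate its norm at $\Delta=0$. The maps $\ad_{H_+}$ and $\ad_{H_-}$ are mutually adjoint, and they commute because $[H_+,H_-]$ telescopes to zero. Hence
\[
\|\ad_{H_++H_-}^k\sigma_0^x\|_2^2=\binom{2k}k\,\|\ad_{H_+}^k\sigma_0^x\|_2^2 .
\]
At $\Delta=0$ the infinite-temperature autocorrelation function of $\sigma_0^x$ is $e^{-4t^2}$ \cite{BJ76,CP77}. So the left side equals $4^k(2k)!/k!$, and $\|\ad_{H_+}^k\sigma_0^x\|_2^2=4^kk!$. This proves \eqref{lower}. $\Box$

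\begin{cor}
Let $\omega$ be any stationary state of the infinite chain, for example a Gibbs state at any temperature. For a local operator $O$, define the spectral measure $\mu$ by $\omega(O^\dagger O(t))=\int e^{it\varepsilon}\mu(d\varepsilon)$. Then
\[
\int e^{a\varepsilon^2}\mu(d\varepsilon)<\infty\quad\hbox{for some }a>0,
\]
and the Lanczos coefficients of $\mu$ satisfy $(b_1\cdots b_k)^{1/k}\le c\sqrt k$.
\end{cor}

{\sl Proof.} The moment of order $2k$ is at most $\|\ad_H^kO\|^2\le c^{k+1}k!$, which gives the first claim. For the normalized measure, $b_1\cdots b_k$ is the least $L^2$ norm of a monic polynomial of degree $k$. It is therefore at most the norm of $\varepsilon^k$. $\Box$

\section{Conclusion}

We have shown that the master equation survives the thermodynamic limit at arbitrary complex time, as an absolutely convergent series equal to the generating function. Convergence comes from the zeros of the two determinants, which outweigh the poles between the two groups of integration variables. The essential singularities of $e^{itE(z)}$ cost only an exponential in $n|t|$. The balance of these two effects gives the growth $e^{c|t|^2}$, and Theorem \ref{growth} shows that this is the true order of growth of local operators.

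Several questions are not settled here. We have not identified the series with the correlation function at finite non-zero temperature, nor in zero field for $-1<\Delta\le0$. The bounds of Section 7 do hold in those cases. We have not proved the convergence of the infinite-volume form factor expansions. Finally, our bound on the Lanczos coefficients concerns their geometric mean, and not each coefficient separately.

\appendix

\section{The finite-chain formula}\label{appA}

Here we prove Lemma \ref{finite}. Define
\[
\Omega_\kappa(\{\alpha\},\{\beta\}|\{\mu\})_{jk}=a(\beta_k)P_+(\beta_k|\{\mu\})\,\varphi(\alpha_j-\beta_k)-\kappa\,d(\beta_k)P_-(\beta_k|\{\mu\})\,\varphi(\beta_k-\alpha_j),
\]
and ${\cal Y}(u)=a(u)P_+(u|\Lambda)+d(u)P_-(u|\Lambda)$. For a set $Z$ of distinct points, the multiple action formula of \cite{KMST02} and Slavnov's scalar product formula \cite{Sla89} give
\begin{multline}\label{KMST}
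\frac{\bigl\langle\prod_{u\in Z}\T_\kappa(u)\bigr\rangle_\Lambda}{\prod_{u\in Z}\tau_1(u|\Lambda)}
=\sum\ \prod_{u\in Z\setminus\{z\}}\frac{\tau_\kappa(u|\{z\}\cup\{\bar\lambda\})}{\tau_1(u|\Lambda)}\ \prod_{k=1}^n\frac{\prod_js(\lambda_j-z_k)}{{\cal Y}(z_k)\prod_{j\ne k}s(z_j-z_k)}\\
\times\det_n\Omega_\kappa(\{z\},\{\lambda\}|\{z\}\cup\{\bar\lambda\})\ \frac{\det_N\Omega_1(\Lambda,\{z\}\cup\{\bar\lambda\}|\Lambda)}{\det_N\Omega_1(\Lambda,\{\lambda\}\cup\{\bar\lambda\}|\Lambda)} .
\end{multline}
The sum is over subsets $\{z\}\subset Z$ and $\{\lambda\}\subset\Lambda$ of equal size $n$, and $\{\bar\lambda\}=\Lambda\setminus\{\lambda\}$. This is eqs.~(4.11)--(4.12) of \cite{KMST05a}. Its two ingredients hold for any sizes of $Z$ and $\Lambda$ and for any vacuum eigenvalues, in particular with the twist $\theta$.

Take $Z=\{x_a\}\cup\{y_b-\eta\}$. By \eqref{inv}, $\langle X[x,y]\rangle_\Lambda$ is $\kappa^{-L'}$ times \eqref{KMST}. We assign one factor $\kappa^{-1}$ to each point of sign $-$. Note that $d(u)=0$ at the points of sign $+$, and $a(u)=0$ at those of sign $-$. Write
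\[
g_{x,y}=\prod_{u\in Z}g_u,\qquad g_u(z)=\frac{s(z-u\pm\eta)}{s(z-u)},
\]
where $\pm$ is the sign of $u$. We evaluate the factors of \eqref{KMST} in turn.

\medskip
1) A point $u\notin\{z\}$ contributes $\prod_jg_u(z_j)/g_u(\lambda_j)$, after the factor $\kappa^{-1}$ is included for sign $-$.

\medskip
2) Consider the $N\times N$ matrices. The column belonging to $z_k$ has entries $\pm{\cal Y}(z_k)\varphi(\Lambda_j-w_k)$, because $\varphi(z-\lambda)=\varphi(\lambda-z-\eta)$. The column belonging to a root $\Lambda_k$ has entries $a(\Lambda_k)P_+(\Lambda_k|\Lambda)G_{jk}$. By Cramer's rule for minors, the ratio of the two determinants is
\[
\prod_{k=1}^n\frac{\pm{\cal Y}(z_k)}{a(\lambda_k)P_+(\lambda_k|\Lambda)}\cdot\det_n\bigl[\nu(\{\lambda_j\})\,\rho(\lambda_j,w_k)\bigr].
\]

3) The Bethe equations say that $a(\lambda_j)P_+(\lambda_j|\Lambda)=-d(\lambda_j)P_-(\lambda_j|\Lambda)$. Dividing the column $\lambda_j$ of $\Omega_\kappa$ by this number gives the transpose of ${\cal M}$. This uses up the denominators in 2).

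\medskip
4) For $u\in Z$ we have the identity
\[
\prod_j\frac{g_u(z_j)}{g_u(\lambda_j)}=V_\pm(u)\prod_j\frac{s(\lambda_j-u)}{s(z_j-u)} .
\]
The factor left over from a point $u=z_k$ is therefore the residue of the left side at $z_k=u$, multiplied by $1/V_+(z_k)$ for sign $+$ and by $-1/(\kappa V_-(z_k))$ for sign $-$.

\medskip
The product of these factors is
\[
\prod_k\Res_{z_k}g_{x,y}\cdot\prod_j\frac{\nu(\{\lambda_j\})}{g_{x,y}(\lambda_j)}\cdot\Phi_n(\lambda|z)\det_n\bigl[\rho(\lambda_j,w_k)\bigr].
\]
It is symmetric in the $\lambda_j$ and vanishes when two of them coincide. The sum over $\{\lambda\}\subset\Lambda$ is thus $1/n!$ times the integral against $\nu^{\otimes n}$. This gives \eqref{ressum}. $\Box$

\section{The zero-field limit}\label{appB}

Here we prove Lemma \ref{zero}. For real $\lambda_1,\dots,\lambda_n$ put
\[
\Xi(\lambda)=\frac12\sum_{a,b}\bigl(|\lambda_a|+|\lambda_b|-|\lambda_a-\lambda_b|\bigr),\qquad
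\Theta(\lambda)=\sum_{a,b}\min(|\lambda_a|,|\lambda_b|).
\]
Let $k_\pm(u)$ be the number of indices with $\pm\lambda_a>u$. Then
\[
\Xi=\int_0^\infty(k_+^2+k_-^2)\,du,\qquad\Theta=\int_0^\infty(k_++k_-)^2\,du .
\]
Hence $\Theta/2\le\Xi\le\Theta$. Also $\Theta\ge\sum_a|\lambda_a|$, and $\Theta$ is non-decreasing in each $|\lambda_a|$.

Let $b>0$, and let $\beta_j,z_k$ be bounded, with $b\,{\rm Im}(\beta_j-z_k)$ bounded away from $\pi\mathbb Z$. Cauchy's determinant formula gives
\begin{equation}\label{cauchy}
\Bigl|\det_n\frac1{\sinh b(\lambda_j+\beta_j-z_k)}\Bigr|\le c^{n^2}e^{-b\,\Xi(\lambda)}.
\end{equation}

\medskip
{\sl The determinant of $\rho$.} Write $\rho_q$ for the solution on $[-q,q]$, extended to $\mathbb R$ by \eqref{lie}, and $\rho_\infty$ for \eqref{rhoinf}. Inverting the convolution operator on the whole line gives
\[
\rho_q(\lambda,w)=\rho_\infty(\lambda,w)+\int_{|\mu|>q}{\cal R}(\lambda-\mu)\,\rho_q(\mu,w)\,d\mu .
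\]
For $0<\Delta\le1$ the resolvent kernel ${\cal R}$ is positive and has integral at most $1/2$ \cite{YY66,Koz18a}. By iteration, $\rho_q(\lambda,w)-\rho_\infty(\lambda,w)$ is the integral of $\rho_\infty(\mu,w)$ against a positive measure. This measure is independent of $w$, is carried by $|\mu|>q$, and has mass at most $1$. In particular $\rho_q\to\rho_\infty$ uniformly.

For $|\lambda_j|\le q$, multilinearity in the rows and \eqref{cauchy} now give
\begin{equation}\label{detrho}
\bigl|\det_n\rho_q(\lambda_j,w_k)\bigr|\le2^n\sup_{|\mu_j|\ge|\lambda_j|}\bigl|\det_n\rho_\infty(\mu_j,w_k)\bigr|\le c^{n^2}e^{-\frac\pi{2\zeta}\Theta(\lambda)}.
\end{equation}

\medskip
{\sl The other factors.} Apart from \eqref{detrho}, the dependence of ${\cal N}$ on $\lambda$ is contained in
\[
W=\det_n{\cal M}\cdot\prod_{a,k}s(\lambda_a-z_k\pm\eta),
\]
where $\pm$ is the sign of $z_k$. We claim that $|W|\le c^{n^2}(1+|\kappa|)^ne^{\Theta}$.

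Let $0<\Delta<1$, so that $\zeta<\pi/2$. For either choice $\epsilon=\pm1$,
\[
\varphi(x)=\frac{e^{-\epsilon x}}{\sinh x}-\frac{e^{-\epsilon(x+\eta)}}{\sinh(x+\eta)},\qquad
\varphi(-x)=\frac{e^{-\epsilon(x-\eta)}}{\sinh(x-\eta)}-\frac{e^{-\epsilon x}}{\sinh x}.
\]
Expanding by rows writes $\det{\cal M}$ as a sum of $4^n$ determinants of the form \eqref{cauchy}, with $b=1$ and $\beta_j\in\{0,\pm\eta\}$. The imaginary parts are near $\pm\zeta/2$ or $\pm3\zeta/2$, so \eqref{cauchy} applies when $r_0$ is small. Each determinant carries the factor $e^{-\epsilon\sum_j\lambda_j}$, which is at most $1$ for a suitable $\epsilon$. Moreover,
\[
|V_\pm(\lambda_j)|\le c^n\exp\Bigl(n|\lambda_j|-\sum_a|\lambda_a-\lambda_j|\Bigr),\qquad
|s(\lambda_a-z_k\pm\eta)|\le c\,e^{|\lambda_a|}.
\]
The product of all these last factors is at most $c^{n^2}e^{2\Xi}$. Together with \eqref{cauchy}, this bounds $|W|$ by $c^{n^2}(1+|\kappa|)^ne^{\Xi}$, and $\Xi\le\Theta$.

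For $\Delta=1$ the functions $\varphi$ in ${\cal M}$ are bounded, and
\[
\frac{|W|}{(1+|\kappa|)^n}\le c^{n^2}\prod_{a,b}\frac{(1+|\lambda_a|)(1+|\lambda_b|)}{1+|\lambda_a-\lambda_b|}
\le c^{n^2}\prod_{a,b}\bigl(1+\min(|\lambda_a|,|\lambda_b|)\bigr)^2\le c^{n^2}e^{\Theta}.
\]

In both cases $\pi/(2\zeta)>1$. Combining the claim with \eqref{detrho}, we obtain
\[
\sup_w|{\cal N}|\le c^{n^2}e^{n|\log|\kappa||}\exp\Bigl(-\Bigl(\frac\pi{2\zeta}-1\Bigr)\sum_a|\lambda_a|\Bigr).
\]
This majorant is integrable and independent of $q$, and it gives \eqref{crude}. $\Box$

\end{document}
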